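\documentclass[11pt]{article}

\usepackage{a4wide}
\usepackage{times}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\parity}{{\rm par}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Lem}{Lemma}

\title{Exponential lower bounds for testing submodular information measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Submodularity is the property of a set function that makes its conditional mutual information non-negative. Seshadhri and Vondr\'ak asked whether it can be tested efficiently: do ${\rm poly}(n,1/\eps)$ evaluations suffice to distinguish a submodular function on $n$ elements from one that has to be changed on an $\eps$-fraction of all subsets to become submodular? Their tester makes $(1/\eps)^{O(\sqrt n\log n)}$ queries, whereas the best previous lower bound known to us is linear in $n$.
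We answer the question in the negative. For every fixed $\eps<1/2$, a tester needs $2^{\Omega(n^{1/52})}$ queries, even if it is adaptive and has two-sided error. For $\eps$ of order $n^{-5}$ it needs $2^{\Omega(\sqrt n)}$ queries, which matches the upper bound up to logarithmic factors in the exponent.
The proof can be phrased by reading an arbitrary submodular function as a measure of information. Its independence relations are rigid enough to enforce a system of linear equations in which a single violation is hard to find and expensive to repair.
\end{abstract}

\section{Introduction}

Many methods for reasoning about a collection of objects assign a number to each of its subsets and then rely on this assignment being submodular. Causal inference is one instance. Steudel, Janzing and Sch\"olkopf~\cite{sjs} observed that the calculus of conditional independence needs very little from Shannon entropy. Every normalized, monotone and submodular function defines a conditional mutual information that is non-negative and obeys the chain rule. As a result, the vanishing of a few information terms forces many others to vanish, and the function decomposes accordingly. Their examples include measures derived from compression schemes, for which submodularity holds at best approximately and is assessed by experiment. Such a function is essentially a black box, and one would like to know how many evaluations it takes to check the axiom.

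Property testing gives this question a precise form. A tester has to accept submodular functions and to reject those that differ from every submodular function on at least an $\eps$-fraction of the domain. Parnas, Ron and Rubinfeld~\cite{prr} studied this for two-dimensional arrays. For set functions on $n$ elements the problem was posed by Seshadhri and Vondr\'ak~\cite{sv}. They showed that checking randomly chosen local inequalities gives a tester with
\begin{equation}\label{upper}
(1/\eps)^{O(\sqrt n\,\log n)}
\end{equation}
queries, and left open whether polynomially many suffice. They also reduced monotonicity testing to this problem, and Blais, Brody and Matulef~\cite{bbm} obtained the lower bound $\Omega(n)$ through that reduction. Efficient testers were later found for functions with a small integer range~\cite{ry} and for bounded functions under $\ell_p$ distances~\cite{bb}. Bhaskar and Kumar~\cite{bk} studied which sets of values certify that a function is not submodular. We are not aware of any superpolynomial lower bound for the original problem.

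Here we prove that no efficient tester exists. The lower bound is $2^{\Omega(\sqrt n)}$ for $\eps$ of order $n^{-5}$, and $2^{\Omega(n^{1/52})}$ for every fixed $\eps<1/2$. Both bounds hold for adaptive testers with two-sided error.

The main difficulty is to show that a function with very few violated inequalities is nevertheless far from \emph{every} submodular function. Our argument can be phrased in the language of \cite{sjs}. Any submodular repair, however it is chosen, obeys the calculus of independence. If it leaves a few typical values unchanged, it inherits the independences these values express, and with them exponentially many further values. We combine this with two other known ideas. Ben-Sasson, Harsha and Raskhodnikova~\cite{bhr} showed that a word violating a single check of a random sparse code can be far from the code and yet hard to detect. Seshadhri and Vondr\'ak~\cite{sv} added a strongly submodular function to switch off unwanted inequalities.

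Section~\ref{secDef} fixes the definitions and Section~\ref{secRigid} derives the rigidity of jointly independent elements. Section~\ref{secCode} describes a linear system in which a violation can be hidden, even if some of the equations are discarded. In Section~\ref{secTags} we express this system by independence relations, and in Section~\ref{secSmall} we prove the first lower bound. Section~\ref{secAmp} shows that taking independent copies of a function raises its distance from submodularity to a constant, which gives the second bound.

\section{Information measures and their testers}\label{secDef}

In this section we introduce the notation and the model. Subsets of an $n$-element set are identified with points $x\in\{0,1\}^n$, and $|x|$ is the number of ones. We write $x+c$ for adding a coordinate $c\notin x$ and $x\oplus c$ for flipping it. For distinct $c,c'\notin x$, the four points $x$, $x+c$, $x+c'$, $x+c+c'$ form a \emph{square} with \emph{middle corners} $x+c$ and $x+c'$. For any real function $R$ put
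\[
I_R(c:c'|x):=R(x+c)+R(x+c')-R(x)-R(x+c+c')\,.
\]
This expression is linear in $R$. The function is submodular if and only if $I_R\geq 0$ on all squares, and modular if and only if $I_R=0$ on all squares. A square with $I_R=0$ is called \emph{tight} for $R$. In the language of \cite{sjs}, $c$ and $c'$ are then independent given $x$.

\begin{Def}[information measure, \cite{sjs}]
A function $R:\{0,1\}^n\to\R$ is an \emph{information measure} if it is submodular and monotone and $R(0)=0$.
\end{Def}

\begin{Def}[tester]\label{defTester}
A function is \emph{$\eps$-far} if it differs from every real-valued submodular function on at least $\eps 2^n$ points. An \emph{$\eps$-tester} is a randomized algorithm that queries values of a function, possibly adaptively, accepts every information measure with probability at least $2/3$, and rejects every $\eps$-far function with probability at least $2/3$.
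\end{Def}

Every tester for submodularity in the usual sense satisfies this definition, and so does every tester for the property of being an information measure. Lower bounds therefore apply to both. Adding coordinates on which a function does not depend preserves information measures and $\eps$-far functions. Hence a lower bound in one dimension holds in all larger dimensions.

\section{Rigidity of jointly independent elements}\label{secRigid}

If $p$ elements are jointly independent, their information is additive on every subset. This is the decomposition theorem of \cite{sjs} for the graph without edges. Joint independence can be read off from only $p+2$ values, so these values determine $2^p$ others. We need the statement without monotonicity.

The \emph{frame} of a $p$-dimensional subcube consists of its bottom point, its top point and the $p$ neighbours of the bottom point in the subcube.

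\begin{Lem}[a frame determines its subcube]\label{lemRigid}
Let $R$ be modular and $G$ submodular on a subcube $\Omega$. If they agree on the frame of $\Omega$, then they agree on $\Omega$.
\end{Lem}
Proof: Identify $\Omega$ with the subsets of $\{1,\dots,p\}$. The function $D=G-R$ is submodular with $D(\emptyset)=0$, so it is subadditive on disjoint sets. Since it vanishes on singletons, $D(S)\leq 0$ for all $S$. Since it vanishes on the full set, $0\leq D(S)+D(S^c)\leq D(S)$. $\Box$\\

To apply the lemma to a repair, we need subcubes whose frames consist of typical points. Let $Y$ be the cube of binary $p\times p$ matrices, and let $\parity(y)\in\{0,1\}^p$ be the vector of row parities of $y\in Y$. A \emph{random subcube} $\Omega\subseteq Y$ is obtained by drawing a uniform matrix and then letting one uniformly chosen entry in each row vary, with independent choices in the rows. The map $\parity$ is a bijection from $\Omega$ to $\{0,1\}^p$, and a uniform point of a random subcube is uniform in $Y$.

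\begin{Lem}[frames are typical]\label{lemFrame}
If $M\subseteq Y$ has density $\mu$, then the frame of a random subcube meets $M$ with probability at most $(p+2)\sqrt{3\mu}$.
\end{Lem}
Proof: Each of the $p+2$ frame points arises by giving the chosen entry in every row a prescribed value. Its density with respect to the uniform distribution is therefore $\prod_{j=1}^p 2N_j/p$, where $N_j$ counts the entries of row $j$ that have the prescribed value. Under the uniform distribution the $N_j$ are independent and binomial, so the second moment of the density is $(1+1/p)^p\leq 3$. By the Cauchy--Schwarz inequality the point lies in $M$ with probability at most $\sqrt{3\mu}$. $\Box$

\section{Linear systems with a hidden violation}\label{secCode}

In this section we describe the source of hardness. Throughout Sections~\ref{secCode}--\ref{secSmall}, $p$ is a positive integer and $m:=2^p$. A \emph{check} is a linear form
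\begin{equation}\label{check}
X_1+\dots+X_h-X'_1-\dots-X'_h
\end{equation}
in real variables, which need not be distinct. A vector $v$ assigns a value $v(X)$ to every variable, and it is a \emph{solution} if all checks vanish on it.

\begin{Lem}[hidden violations]\label{lemCode}
There is a constant $\beta\in(0,1/10]$ such that for every $p$ there is a system of checks, with $m$ distinguished ones indexed by $i\in\{0,1\}^p$, that has the following properties.
\begin{enumerate}
\item[(1)] There are at most $(p+1)m$ checks, each with $2\leq h\leq 20$. Every variable occurs in at least one and at most $10$ checks.
\item[(2)] Let $Q$ be a set of at most $\beta m$ variables. For all but at most $|Q|$ indices $i$, there is an integer vector that vanishes on $Q$ and on which check $i$ equals $1$ and all other checks vanish.
\item[(3)] Let $B$ be a set of at most $\beta m$ checks. For all but at most $|B|$ indices $i$, check $i$ is not in $B$ and the following holds. Every real vector on which check $i$ is non-zero and all other checks outside $B$ vanish has more than $\beta m$ non-zero entries.
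\end{enumerate}
\end{Lem}

The proof is given in Appendix~\ref{appCode}. Property (2) says that a violation of a random distinguished check is usually invisible on a given small set of variables. Property (3) says that the violation is expensive to remove. Statements of this kind without the set $B$ go back to \cite{bhr}. We need $B$ because a repair can afford to disable a small fraction of the checks.

\section{Linear systems as independence relations}\label{secTags}

We now express the system of Lemma~\ref{lemCode} by the tight squares of a submodular function on a small cube, whose points we call \emph{tags}. Values of variables are stored at \emph{home} tags. The remaining tags serve as reference points.

\begin{Lem}[realization by tight squares]\label{lemTags}
There are a dimension $d$ with $2^d=O(p^4m)$, an integer-valued submodular function $R_0$ on $\{0,1\}^d$, a set $H$ of home tags with $0\notin H$, and distinct tags $t_X\in H$ for the variables $X$, with the following properties.
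\begin{enumerate}
\item[(1)] Every vector $v$ defines a function $\phi_v$ on tags that vanishes outside $H$ and satisfies $\phi_v(t_X)=v(X)$. For each tag $t$, the value $\phi_v(t)$ depends on a fixed set of at most $40$ entries of $v$.
\item[(2)] Every square that is tight for $R_0$ is tight for the indicator function $\one_H$, and for $\phi_v$ whenever $v$ is a solution.
\item[(3)] For every set $P$ of tags outside $H$ there is a set $B$ of at most $10|P|$ checks such that the following holds. If a function $\xi$ vanishes outside $H\cup P$ and satisfies $I_\xi\geq 0$ on all squares that are tight for $R_0$, then all checks outside $B$ vanish on the vector $X\mapsto\xi(t_X)$.
\end{enumerate}
\end{Lem}
Proof: We first split the checks into equations that fit on a square. We then connect different occurrences of a variable by paths, and finally choose $R_0$.

\vspace{0.1cm}\noindent
\emph{Equations.} For each check (\ref{check}) introduce auxiliary variables $W_1,\dots,W_h$ and the equations
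\begin{equation}\label{four}
W_j+X_j=W_{j+1}+X'_j\qquad(1\leq j\leq h,\quad W_{h+1}:=W_1)\,.
\end{equation}
Their sum states that the check vanishes. Extend every vector $v$ by setting $v(W_1)=0$ and $v(W_{j+1})=v(W_j)+v(X_j)-v(X'_j)$ for $j<h$. If $v$ is a solution, all equations (\ref{four}) hold.

Let $r$ be the least integer with $2^r\geq 160(p+1)m$. The cube $\{0,1\}^r$, with points $x$, splits into $2^{r-2}$ squares in the directions $x_1,x_2$. Assign two of these squares to each equation. Label the middle corners of the first with the two variables on the left of the equation, and its other corners with those on the right. Label the second square the other way round. Give each remaining point a label of its own, to which every $v$ assigns the value $0$. Let $\pi$ be a permutation of $\{0,1\}^r$ whose cycles are the classes of equally labelled points.

\vspace{0.1cm}\noindent
\emph{Wires.} By the rearrangeability of the Bene\v{s} network~\cite{benes}, every permutation of $\{0,1\}^r$ is a product of $2r-1$ permutations, each of which consists of disjoint transpositions along edges of one direction. We call these the \emph{rounds} of $\pi$.

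Let $S$ be the least power of two with $S\geq 6r$, and put $\ell=1+\log_2 S$. A word $w\in\{0,1\}^\ell$ consists of a \emph{lane} bit and a \emph{stage} modulo $S$. The stage is written in a cyclic Gray code, with stage $0$ as the zero word. In the cube of pairs $z=(x,w)$ we construct, for every $x$, a path from $(x,0)$ to $(\pi(x),0)$ that passes once through all stages.

Round $j$ is carried out in stages $3j-2$, $3j-1$ and $3j$. For each transposition of this round, one of the two paths involved changes to lane $1$ in stage $3j-2$. In stage $3j-1$ both flip the relevant coordinate of $x$, each in its own lane. In stage $3j$ the first path returns to lane $0$. Apart from these moves, paths only advance from one stage to the next. Different paths meet only at their endpoints.

The edges of the paths are called \emph{wires}. The points of the path starting at $(x,0)$ inherit the label of $x$, which is consistent by the choice of $\pi$. Points with the same label are connected by wires. A wire that flips $w_j$ has \emph{colour} $j\in\{1,\dots,\ell\}$, and a wire that flips a coordinate of $x$ has colour $0$. For each $w$, all wires of colour $0$ at this $w$ have a common direction $c(w)$. If there are none, as for $w=0$, we put $c(w)=1$.

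Let $\chi_c(z)$ be $0$ if the edge through $z$ in direction $c$ is a wire, and $1$ otherwise. Define
\begin{align*}
u_0(z)&:=x_{c(w)}\,\chi_{c(w)}(z)+2\big(|x|-x_{c(w)}\big)+2r|w|\,,\\
u_j(z)&:=w_j\,\chi_{w_j}(z)+2\big(|z|-w_j\big)\qquad (1\leq j\leq \ell)\,,
\end{align*}
where $\chi_{w_j}$ refers to the direction of the coordinate $w_j$. Then $u_j$ is constant on each wire of colour $j$ and increases by at least $1$ along every other upward edge. For $w=0$ all $u_j$ are affine in $x$.

\vspace{0.1cm}\noindent
\emph{The function $R_0$.} A tag is a triple $t=(z,a,b)$ with \emph{guard} coordinates $a=(a_0,\dots,a_\ell)$ and $b=(b_0,\dots,b_\ell)$. Thus $d=r+3\ell+2$ and $2^d=O(p^4m)$. Home tags are those with $a=(0,\dots,0)$ and $b=(1,\dots,1)$, and we identify them with the points $z$. Let $\Gamma(z)$ be $x_1x_2|w|$ plus the sum of the products of all pairs of distinct coordinates of $z$ other than the pair $x_1,x_2$. With $A:=1+4\sum_j\max u_j$, put
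\[
R_0(z,a,b):=-\sum_{j=0}^{\ell}(a_j+b_j-1)\,u_j(z)-A\,\Gamma(z)-\binom{|a|+|b|}{2}\,.
\]
On a square with two guard directions, $I_{R_0}=1$. On a square with directions $c$ and $a_j$, or $c$ and $b_j$, where $c$ is a coordinate of $z$, we have $I_{R_0}=u_j(z+c)-u_j(z)$. On a square with two directions of $z$, the term $-A\Gamma$ contributes at least $A$, and so outweighs the first term, unless the directions are $x_1,x_2$ and $w=0$. In that case both terms contribute $0$. Hence $R_0$ is submodular, and its tight squares are exactly
\begin{enumerate}
\item[(i)] those spanned by a wire of colour $j$ and one of the guards $a_j,b_j$, and
\item[(ii)] those with directions $x_1,x_2$ and $w=0$,
\end{enumerate}
in both cases with arbitrary values of the other guards.

\vspace{0.1cm}\noindent
\emph{Verification.} Let $\phi_v(t)$ be the value under $v$ of the label of $t$ if $t$ is a labelled home tag, and $0$ otherwise. Let $t_X$ be any home tag with label $X$. This gives (1). The home corners of a square of type (i), if it has any, are the two ends of a wire. A square of type (ii) has no home corner, or carries an equation, or carries only the value $0$. This gives (2).

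For (3), call a label \emph{damaged} if flipping a single guard of some home tag with that label gives a tag in $P$. At most $|P|$ labels are damaged. Let $B$ consist of the checks whose equations contain a damaged label, so that $|B|\leq 10|P|$. Consider a wire of colour $j$ between home tags $t$ and $t+c$ whose label is not damaged. In the square obtained by raising $a_j$, the two new corners have $\xi=0$, so $I_\xi\geq0$ reads $\xi(t+c)\geq\xi(t)$. The square obtained by lowering $b_j$ likewise gives $\xi(t)\geq\xi(t+c)$. Therefore $\xi$ is constant on the tags with any given undamaged label. For a check outside $B$, the two squares assigned to each of its equations (\ref{four}) now yield opposite inequalities. So these equations hold, and the check vanishes. $\Box$

\section{Lower bound for polynomially small distance}\label{secSmall}

In this section we place one copy of the system over every matrix $y\in Y$. Given vectors $(v_y)_{y\in Y}$ and constants $K_0,K$, define a function on $\{0,1\}^d\times Y$ by
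\begin{equation}\label{defR}
R(t,y):=K R_0(t)-K|t|\,|y|+\phi_{v_y}(t)-K_0|y|^2\,\one_H(t)\,.
\end{equation}
For $t\notin H$ it is modular in $y$. This is where Lemma~\ref{lemRigid} will apply.

\begin{Lem}[solutions give submodular functions]\label{lemYes}
If all $v_y$ are solutions and $|\phi_{v_y}(t)|\leq M_0$ for all $t,y$, then $R$ is submodular for $K_0=2M_0$ and $K=4(M_0+K_0p^4)$.
\end{Lem}
Proof: On a square with two directions in $Y$, we have $I_R=0$ if $t\notin H$ and $I_R\geq 2K_0-4M_0=0$ if $t\in H$. The sum of the last two terms of (\ref{defR}) has absolute value at most $K/4$, so it contributes at least $-K$ on any square. On a square with one tag direction and one direction in $Y$, the first two terms contribute $K$. On a square with two tag directions they contribute at least $K$, unless the square is tight for $R_0$. In that case $I_R=0$ by Lemma~\ref{lemTags}(2). $\Box$\\

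We now violate one check over each $y$. Its position varies with $y$ in such a way that every position occurs once in each random subcube.

\begin{Lem}[moving violations give far functions]\label{lemNo}
There is a constant $c_0>0$ with the following property. Let $s\in\{0,1\}^p$, and suppose that for every $y$ the check with index $\parity(y)\oplus s$ equals $1$ on $v_y$ while all other checks vanish. Then $R$ is $c_0p^{-10}$-far, for all $K_0$ and $K$.
\end{Lem}
Proof: Suppose that a submodular function $G$ differs from $R$ on a set $M$ of density $\delta<c_0p^{-10}$. Draw a random subcube $\Omega\subseteq Y$. Let $P$ be the set of tags $t\notin H$ for which $(t,y)\in M$ for some $y$ in the frame of $\Omega$, and let $N$ be the number of points of $M$ in $\{0,1\}^d\times\Omega$. Lemma~\ref{lemFrame} and the concavity of the square root give
\[
{\mathbb E}|P|\leq (p+2)\,2^d\sqrt{3\delta}\,,\qquad\qquad {\mathbb E}N=\delta\,2^d m\,.
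\]
Since $2^d=O(p^4m)$, for small enough $c_0$ these expectations are below $\beta m/30$ and $\beta m^2/6$, respectively. By Markov's inequality we can fix $\Omega$ such that
\begin{equation}\label{small}
|P|\leq \beta m/10\qquad\hbox{and}\qquad N<\beta m^2/2\,.
\end{equation}
Let $B$ be the set of checks that Lemma~\ref{lemTags}(3) assigns to $P$. It has at most $\beta m$ elements, and it is the same for all $y\in\Omega$.

For $y\in\Omega$ put $\xi_y(t):=\phi_{v_y}(t)+G(t,y)-R(t,y)$. By Lemma~\ref{lemRigid}, $G$ and $R$ agree on $\{t\}\times\Omega$ for every $t\notin H\cup P$, so $\xi_y$ vanishes outside $H\cup P$. The difference $G(\cdot,y)-\xi_y$ is a linear combination of $R_0$, $|t|$ and $\one_H$. Hence $I_{\xi_y}=I_{G(\cdot,y)}\geq0$ on every square that is tight for $R_0$, and all checks outside $B$ vanish on the vector $X\mapsto\xi_y(t_X)$.

As $y$ runs through $\Omega$, the index $i=\parity(y)\oplus s$ takes every value once. So for at least $m-|B|\geq m/2$ points $y\in\Omega$, this index is not an exception in Lemma~\ref{lemCode}(3). For such $y$ consider the vector
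\[
X\mapsto \xi_y(t_X)-v_y(X)=G(t_X,y)-R(t_X,y)\,.
\]
Check $i$ equals $-1$ on it, and all other checks outside $B$ vanish. It therefore has more than $\beta m$ non-zero entries. Summing over these $y$ gives $N>\beta m^2/2$, contradicting (\ref{small}). $\Box$\\

It remains to show that the two kinds of functions look alike.

\begin{Theorem}[lower bound for small distance]\label{thmSmall}
There is a constant $c>0$ such that, for all sufficiently large $n$, every $cn^{-5}$-tester on $\{0,1\}^n$ makes at least $2^{c\sqrt n}$ queries.
\end{Theorem}
Proof: Put $p=\lfloor\sqrt{n/2}\rfloor$. For large $n$ we have $d+p^2\leq n$, and $c_0p^{-10}\geq c_0n^{-5}$. It suffices to show that every $c_0p^{-10}$-tester on $\{0,1\}^d\times Y$ makes more than $\beta m/40$ queries.

Let $\Lambda$ be the lattice of integer solutions, and fix a basis of it. For an integer $L$, draw $v^0_y\in\Lambda$ independently for each $y$, with coefficients uniform in $\{-L,\dots,L\}$. By Lemma~\ref{lemCode}(2) with $Q=\emptyset$, there is for every $i$ an integer vector $e_i$ on which check $i$ equals $1$ and all other checks vanish. We define two distributions on functions (\ref{defR}) by
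\[
\hbox{YES:}\quad v_y=v^0_y\,,\qquad\qquad \hbox{NO:}\quad v_y=v^0_y+e_{\parity(y)\oplus s}\,,
\]
where $s\in\{0,1\}^p$ is uniform and independent of the $v_y^0$. In both we use the same constants $K_0,K$, chosen as in Lemma~\ref{lemYes} so that all YES functions are submodular. All NO functions are $c_0p^{-10}$-far by Lemma~\ref{lemNo}. There are finitely many YES functions, and they share their value at the origin because $0\notin H$. Adding one fixed modular function to both distributions thus turns all YES functions into information measures. This affects neither distances nor what queries reveal, so we ignore it.

Fix a sequence $\bf q$ of $q\leq\beta m/40$ query points. By Lemma~\ref{lemTags}(1), the answers depend only on the entries of $v_y$ in sets $Q_y$ with $\sum_y|Q_y|\leq 40q\leq\beta m$. Call $s$ \emph{safe} for $\bf q$ if, for every $y$, the index $\parity(y)\oplus s$ is not an exception in Lemma~\ref{lemCode}(2) for $Q_y$. At most $\beta m$ values of $s$ are unsafe.

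Let $s$ be safe. For every $y$ there is an integer vector $e'_y$ that vanishes on $Q_y$ and gives the checks the same values as $e_{\parity(y)\oplus s}$. Given $s$, the NO answers to $\bf q$ are therefore the answers obtained from the vectors
\[
v^0_y+\big(e_{\parity(y)\oplus s}-e'_y\big)\,.
\]
The term in brackets is an element of $\Lambda$ that does not depend on $L$. Shifting by it changes the distribution of $v_y^0$ by an amount that tends to $0$ in total variation as $L\to\infty$. The same then holds for the distance between the YES answers and the NO answers given $s$.

Now consider a deterministic adaptive algorithm with $q$ queries. Its acceptance probability is the sum, over all sequences $\bf q$, of the probability that the answers to $\bf q$ lead it to ask $\bf q$ and accept. In the NO case, keep only the safe values of $s$ in each term. This gives
\[
\Pr\nolimits_{\rm NO}[\hbox{accept}]\;\geq\;(1-\beta)\Pr\nolimits_{\rm YES}[\hbox{accept}]-\tau(L)\,,
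\]
where $\tau(L)$ is the sum of the above total variation distances over all pairs of a sequence $\bf q$ and a safe $s$. The set of these pairs is finite and depends on neither $L$ nor the algorithm, so $\tau(L)\to0$. By averaging, the inequality extends to randomized algorithms. For large $L$ the two acceptance probabilities cannot be at least $2/3$ for YES and at most $1/3$ for NO, since $\beta\leq1/10$. $\Box$\\

Together with (\ref{upper}), this shows that for $\eps=cn^{-5}$ the query complexity of testing submodularity lies between $2^{\Omega(\sqrt n)}$ and $2^{O(\sqrt n\log^2 n)}$.

\section{Constant distance from independent copies}\label{secAmp}

In this section we remove the dependence of $\eps$ on $n$. For a function $R$ on $\{0,1\}^n$ let
\[
R^{(k)}(x_1,\dots,x_k):=R(x_1)+\dots+R(x_k)\,,
\]
which describes $k$ independent copies of the same system. We call $x_1,\dots,x_k$ the \emph{blocks}. If $R$ is an information measure, so is $R^{(k)}$. If $R$ is far, a repair has to act on every block, but it might concentrate all its changes on one small set. The independence of the blocks rules this out.

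We use the standard fact that a monotone function $f:\{0,1\}^N\to\{0,1\}$ satisfies $\sum_c\Pr_x[f(x)\neq f(x\oplus c)]\leq\sqrt N$ for uniform $x$ (see \cite{od}, Section 2.3).

\begin{Lem}[distance amplification]\label{lemAmp}
For every $\gamma\in(0,1)$ there is a constant $C_\gamma$ such that the following holds. If $R:\{0,1\}^n\to\R$ is $\eps$-far and $k\geq C_\gamma n^5/\eps^4$, then $R^{(k)}$ is $\frac{1-\gamma}{2}$-far.
\end{Lem}
Proof: Let $G$ be submodular and put $E=G-R^{(k)}$. For a coordinate $c$, let $s_c(x)\in\{-1,0,1\}$ be the sign of the increment of $E$ along the upward edge through $x$ in direction $c$. It does not depend on coordinate $c$ of $x$.

First fix all blocks but one. On the remaining block, $E$ takes no value on more than a fraction $1-\eps$ of the points. Otherwise the restriction of $G$, minus a constant, would be a submodular function too close to $R$. Two independent points of the block therefore have different values of $E$ with probability at least $\eps$. Passing from one to the other coordinate by coordinate shows that
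\begin{equation}\label{edges}
\Pr[s_c(x)\neq0]\geq\eta:=\eps/n
\end{equation}
when this block of $x$ and the coordinate $c$ in it are uniform. This holds for every value of the other blocks.

Next, squares with directions in different blocks are tight for $R^{(k)}$, so $I_E=I_G\geq0$ on them. Thus $s_c$ is non-increasing in every coordinate outside the block of $c$. Fix that block and apply the stated fact to the indicators of $s_c<0$ and $s_c\leq0$. Averaging over the block gives
\[
\sum_{c'\ {\rm outside\ the\ block\ of}\ c}\ \Pr_x[s_c(x)\neq s_c(x\oplus c')]\leq 2\sqrt{nk}\,.
\]
The part of this sum belonging to a uniformly chosen other block has expectation at most $\theta:=2\sqrt{nk}/(k-1)\leq4\sqrt{n/k}$.

Put $\nu=\lceil\eta^{-1}\ln(2/\gamma)\rceil$. Choose $\nu$ distinct blocks at random, a uniform coordinate $c_j$ in the $j$-th chosen block, and a uniform point $x$. Call $x$ \emph{good} for $c_1,\dots,c_\nu$ if
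\begin{enumerate}
\item[(a)] $s_{c_j}(x)\neq0$ for some $j$, and
\item[(b)] $s_{c_j}(x\oplus c_{j'})=s_{c_j}(x)$ for all $j\neq j'$.
\end{enumerate}
Condition (b) fails with probability at most $\nu^2\theta$. To treat (a), draw another uniform point $x'$. Let $x^{(j)}$ agree with $x'$ on the chosen blocks other than the $j$-th, and with $x$ elsewhere. Replacing coordinates one at a time shows that $s_{c_j}(x^{(j)})\neq s_{c_j}(x)$ with probability at most $\nu\theta$. Conditionally on the choice of blocks, on $x'$ and on the unchosen blocks of $x$, the signs $s_{c_j}(x^{(j)})$ are independent. By (\ref{edges}), each is non-zero with probability at least $\eta$. Altogether, $x$ fails to be good with probability at most
\[
(1-\eta)^\nu+2\nu^2\theta\leq\gamma/2+8\nu^2\sqrt{n/k}\leq\gamma\,,
\]
provided that $C_\gamma$ is large enough.

Fix $c_1,\dots,c_\nu$ for which at least a fraction $1-\gamma$ of all points is good. Map each good $x$ to $x\oplus c_j$, where $j$ is the first index with $s_{c_j}(x)\neq0$. By (b), the image has the same signs $s_{c_1},\dots,s_{c_\nu}$ as $x$. So $j$ can be recovered from the image, and the map is injective. It also changes the value of $E$, and hence sends good points with $E=0$ to points with $E\neq0$. If $\delta$ is the density of the set where $E\neq0$, we obtain $(1-\gamma)-\delta\leq\delta$. $\Box$

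\begin{Theorem}[lower bound for constant distance]\label{thmConst}
For every fixed $\eps\in(0,1/2)$, every $\eps$-tester on $\{0,1\}^n$ makes $2^{\Omega(n^{1/52})}$ queries.
\end{Theorem}
Proof: Put $\gamma=1-2\eps$. In dimension $n_0$ and for distance $cn_0^{-5}$, Lemma~\ref{lemAmp} applies with some $k=O(n_0^{25})$. We can therefore choose $n_0=\Omega(n^{1/26})$ with $kn_0\leq n$. A query to $R^{(k)}$ is answered by $k$ queries to $R$. So an $\eps$-tester in dimension $n$ with $q$ queries yields a $cn_0^{-5}$-tester in dimension $n_0$ with $kq$ queries. Theorem~\ref{thmSmall} gives $q\geq2^{c\sqrt{n_0}}/k=2^{\Omega(n^{1/52})}$. $\Box$

\section{Conclusions}

We have shown that submodularity of a black-box set function cannot be tested with polynomially many queries, even at constant distance. The argument can be read as treating a hypothetical repair as a measure of information and following the consequences of the independences it inherits. Within one copy of the construction, these independences enforce a linear system whose violations are rare but costly. Across copies, they prevent the cost from being shared.

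For distance of order $n^{-5}$ the exponent $\sqrt n$ is optimal up to logarithmic factors. For constant distance our bound is not tight: the exponents $1/52$ and $1/2$ remain apart, and we have not tried to optimize the former. The hard functions also take very large values. Our results therefore leave room for efficient testers when the range is small or the function comes from a particular family, such as a given compression scheme.

\appendix

\section{Proof of Lemma \ref{lemCode}}\label{appCode}

The proof uses expansion arguments of the kind familiar from \cite{ss,bhr}.

\vspace{0.2cm}\noindent
\emph{A sparse graph.} Take independent uniform permutations $\sigma_{a,b}$ of $\{0,1\}^p$ for $1\leq a\leq4$ and $1\leq b\leq9$. They define a $36$-regular bipartite multigraph with $m$ vertices on each side and edges $(i,\sigma_{a,b}(i))$. Fix $\alpha>0$ with $6\cdot2^{36}\sqrt\alpha\leq1/3$, and put $\beta=\alpha/20$. We claim that the permutations can be chosen such that
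\begin{enumerate}
\item[(*)] every set of $k$ vertices with $1\leq k\leq\alpha m$ spans fewer than $3k/2$ edges.
\end{enumerate}
There are at most $(6m/k)^k$ sets of $k$ vertices, and at most $36k$ edges start in the left part of such a set. Any given $\lceil3k/2\rceil$ of these edges all end in its right part with probability at most $(k/m)^{3k/2}$. So (*) fails with probability at most
\[
\sum_{1\leq k\leq\alpha m}\big(6\cdot2^{36}\sqrt{k/m}\,\big)^k\leq\sum_{k\geq1}3^{-k}<1\,.
\]

\noindent
\emph{The system.} The checks are the pairs $(j,i)$ with a \emph{layer} $j\in\{0,\dots,p\}$ and $i\in\{0,1\}^p$. Those in layer $0$ are the distinguished ones. Each check owns four variables, its \emph{outputs}, which belong to the same layer. For $j<p$, output $a$ of $(j,i)$ fills one \emph{input slot} of $(j+1,\sigma_{a,b}(i))$ for each $b=1,\dots,9$. Checks in layer $0$ thus have no input slots, and all others have $36$. A check is the signed sum of its outputs and input slots, with equally many signs of each kind. This gives property (1). For a set of variables or checks, a subscript $j$ denotes its part in layer $j$.

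\vspace{0.2cm}\noindent
\emph{Property (2).} We define \emph{blocked} variables and checks, starting from the last layer. A variable is blocked if it lies in $Q$ or fills an input slot of a blocked check. A check is blocked if all four of its outputs are blocked. If $Q$ is empty, nothing is blocked. Otherwise, let $A$ be the set of blocked checks. Clearly $|A_p|\leq|Q_p|$, and we show by downward induction that $|A_j|\leq|Q_j|+|A_{j+1}|$.

If this fails, take $A'\subseteq A_j$ with $|A'|=|Q_j|+|A_{j+1}|+1$. Regard $A'$ as left vertices and $A_{j+1}$ as right vertices. Together they are at most $2|Q|+1\leq\alpha m$ vertices, and they span at least
\[
4|A'|-|Q_j|\geq3|A'|\geq\tfrac32\big(|A'|+|A_{j+1}|\big)
\]
edges. This contradicts (*). Hence $|A_0|\leq|Q|$.

For an unblocked check $(0,i)$ we construct the required vector layer by layer, giving all blocked variables the value $0$. A blocked check then vanishes, because all its inputs and outputs are blocked. An unblocked check has an unblocked output, with coefficient $\pm1$. We set this output to the integer that gives the check its required value, and set its other outputs to $0$.

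\vspace{0.2cm}\noindent
\emph{Property (3).} For a set $S$ of variables in a layer $j<p$, let $U(S)$ be the set of checks in which $S$ fills exactly one input slot. We first show that
\begin{equation}\label{unique}
|U(S)|\geq3|S|\qquad\hbox{whenever }|S|\leq2\beta m\,.
\end{equation}
Let $W$ be the set of checks in which $S$ fills at least two input slots, and let $f$ be the total number of these slots. Then $2|W|\leq f\leq9|S|$. The owners of $S$ together with $W$ are at most $|S|+f/2\leq\alpha m$ vertices and span at least $f$ edges. By (*) we have $f\leq\frac32(|S|+f/2)$, that is, $f\leq6|S|$. Since $|U(S)|=9|S|-f$, this proves (\ref{unique}).

We now define sets $Z_j$ of checks and $C_j$ of variables, starting with $Z_p=B_p$ and $C_p=\emptyset$. For $j<p$, let $C_j$ be a largest set of variables in layer $j$ that satisfies
\[
|C_j|\leq2\beta m\qquad\hbox{and}\qquad|U(C_j)\setminus Z_{j+1}|\leq2|C_j|\,.
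\]
Let $Z_j$ consist of $B_j$ and the owners of the variables in $C_j$. By (\ref{unique}), $|C_j|\leq|Z_{j+1}|$, and so $|Z_j|\leq|B_j|+|Z_{j+1}|$. All $Z_j$ and $C_j$ therefore have at most $|B|\leq\beta m$ elements.

Let $S$ be a non-empty set of at most $\beta m$ variables in a layer $j<p$, disjoint from $C_j$. The maximality of $C_j$ gives $|U(C_j\cup S)\setminus Z_{j+1}|>2|C_j|+2|S|$. At most $2|C_j|$ of these checks lie in $U(C_j)$. Consequently,
\begin{enumerate}
\item[(**)] more than $2|S|$ checks outside $Z_{j+1}$ have exactly one input slot filled by $S$ and none filled by $C_j$.
\end{enumerate}

We claim that every $i$ with $(0,i)\notin Z_0$ has the property stated in (3). This check is not in $B$. Suppose that a vector $e$ with at most $\beta m$ non-zero entries makes it non-zero, while all other checks outside $B$ vanish. Let $S_j$ be the set of variables in layer $j$, outside $C_j$, on which $e$ is non-zero. Check $(0,i)$ has no inputs, so it has a non-zero output, and this output is not in $C_0$. Thus $S_0\neq\emptyset$.

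Suppose that $S_j\neq\emptyset$ for some $j<p$, and apply (**) to $S_j$. Each of the checks obtained has exactly one non-zero input slot and vanishes on $e$, so it has a non-zero output. This output is not in $C_{j+1}$, since the check is not in $Z_{j+1}$. Different checks have different outputs, and therefore $|S_{j+1}|\geq2|S_j|$. It follows that $|S_p|\geq2^p>\beta m$, a contradiction. $\Box$

\end{document}
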